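# Square integrability is the threshold for strong solutions: a Kato-class drift with no strong solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bass and Chen proved that Brownian motion with a Kato-class drift exists and is unique in law. We show that in every dimension $d\ge2$ it need not be a strong solution. Our drift is explicit, time-independent, divergence-free and in $L^p_{\rm loc}$ for all $p<2$, and strong existence fails from every starting point. The integrability is sharp on the logarithmic scale: a Kato-class drift with $|b|^2/\log(e+|b|)\in L^1_{\rm loc}$ has a strong solution from almost every point, and no higher power of the logarithm is admissible. The same construction shows that the Watanabe–Yamada modulus $r\log^{1/2}(1/r)$ for diffusion coefficients has the optimal exponent, even for diagonal, uniformly elliptic matrices.

## 1. Introduction

Let $d\ge 2$, let $b:\mathbb R^d\to\mathbb R^d$ be Borel, and consider
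$$dX_t=b(X_t)\,dt+dW_t. \tag{1.1}$$
A *solution* is a continuous adapted process, on a filtered probability space carrying a Brownian motion $W$, such that $\int_0^t|b(X_s)|ds<\infty$ for all $t$ and (1.1) holds. A solution started at a point is *strong* if it is adapted to the completed filtration of $W$.

We write $\langle g\rangle_{x,r}$ for the mean of $g$ over the ball $B_r(x)$. The Kato class $\mathcal K$ consists of the Borel functions and vector fields $g$ with
$$\lim_{r\to0}\sup_x\int_{B_r(x)}|x-y|^{1-d}|g(y)|\,dy=0 .$$

### Known results

*Weak solutions.* Bass and Chen [2] proved weak existence and uniqueness for drifts in $\mathcal K$, including measures. Kinzebulatov [9, 10] constructed Feller processes for the larger class of weakly form-bounded drifts, defined by $|b|\le\delta(\lambda-\Delta)^{1/2}$ in the sense of forms, and for measures of this type. Kinzebulatov and Semenov [12] showed that for vector fields these processes solve (1.1). These conditions involve only the first power of $|b|$.

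*Strong solutions.* The theory of Zvonkin [23], Veretennikov [20] and Krylov–Röckner [14] has been extended to critical drifts. This was done for almost every starting point by Beck–Flandoli–Gubinelli–Maurelli [3], and for every starting point by Krylov (see [13]) and Röckner–Zhao [17]. Kinzebulatov–Madou [11] and Luo–Zhao [16] treat form-bounded drifts, $|b|^2\le\delta(\lambda-\Delta)$ with small $\delta$. Yang and Zhang [22] prove strong well-posedness when
$$\sup_{x,\ r\le1}r^{\alpha}\langle|b|^p\rangle_{x,r}^{1/p}<\infty \tag{1.2}$$
holds with $p=2$ and some $\alpha<1$. All these results require $b\in L^2_{\rm loc}$. They leave open whether the Bass–Chen process is always a strong solution.

*Counterexamples.* Hess-Childs and Rowan [7] found, for each $\alpha>0$, a drift in $L^\infty_tC^{-\alpha}_x$ with weak uniqueness and no strong solution. Luo and Zhao [16] found one in $L^\infty_tL^d_x$, for the solution started at the origin. Both drifts depend on time and are smooth for $t>0$, so the failure is created at one singular instant.

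*Diffusion coefficients.* For $dX=\sigma(X)dW$, Yamada and Watanabe [21] proved pathwise uniqueness in dimension one if $\sigma\in C^{1/2}$. In all dimensions they proved it if $\sigma$ has modulus of continuity $r\log^{1/2}(1/r)$. The counterexamples near this modulus in [21] and in Swart [19] have degenerate $\sigma$. Barlow's nondegenerate examples [1] have Hölder exponent below $1/2$. Those of Le Jan and Raimond [15] use infinitely many Brownian motions.

### New results

Call an equation **purely weak** if, for every starting point $x$, the following hold.

- A solution exists, and the joint law $P_x$ of $(X,W)$ is unique.
- For every $t>0$, the conditional law of $X|_{[0,t]}$ given $W$ almost surely has no atoms.

Such an equation has no strong solution, and pathwise uniqueness fails, from every point and on every time interval.

**Theorem 1.** For every $d\ge2$ there is a $\mathbb Z^d$-periodic, divergence-free vector field $b$ such that:

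1. (1.2) holds for all $1\le p<2$ and all $\alpha>0$; in particular $b\in\mathcal K$;
2. $|b|^2/\log^\gamma(e+|b|)\in L^1_{\rm loc}$ for all $\gamma>1$;
3. equation (1.1) is purely weak.

Kato-class drifts are weakly form-bounded with arbitrarily small $\delta$. So the processes of [2, 9, 10, 12] are in general not strong solutions, and the exponent $p=2$ in [22] cannot be lowered. Our drift also lies in $C^{-\alpha}$ for all $\alpha>0$ at once, which gives a time-independent counterexample in the regularity range of [7].

The next theorem shows that the integrability in Theorem 1 is sharp. A solution has *finite energy* if $\int_0^t|b(X_s)|^2ds<\infty$ a.s. for all $t$.

**Theorem 2.**

1. If $b\in\mathcal K$ and $|b|^2/\log(e+|b|)\in L^1_{\rm loc}$, then strong existence and pathwise uniqueness hold for (1.1) from almost every point.
2. If $b\in L^2_{\rm loc}$ is arbitrary, then from almost every point pathwise uniqueness holds among finite-energy solutions, and every such solution is strong.
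3. If $b\in L^2_{\rm loc}$ is $\mathbb Z^d$-periodic and divergence-free, then (1.1) has a strong finite-energy solution from almost every point.

**Theorem 3.** For every $\gamma>1/2$ there is a periodic function $\sigma:\mathbb R\to[1,2]$ with
$$|\sigma(s)-\sigma(t)|\le C|s-t|\log^\gamma(1/|s-t|)\qquad(|s-t|\le\tfrac12)$$
such that the system
$$dX^1=\sigma(X^2)\,dW^1,\qquad dX^2=\sigma(X^1)\,dW^2 \tag{1.3}$$
is purely weak. There is also a periodic $\sigma:\mathbb R\to[1,2]$, lying in $W^{1,p}_{\rm loc}$ for all $p<2$ and in $C^\alpha$ for all $\alpha<1$, for which (1.3) is purely weak.

Thus in dimension two, uniform ellipticity together with Hölder continuity of every order below one does not give a strong solution.

### Method

The key idea of [9, 10] is to write the resolvent of the perturbed operator in terms of the free resolvent $R$ as
$$R+R|b|^{1/p'}\big(1-b^{1/p}\cdot\nabla R\,|b|^{1/p'}\big)^{-1}b^{1/p}\cdot\nabla R,\qquad b^{1/p}=b|b|^{1/p-1}. \tag{1.4}$$
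The middle factor is controlled by the first power of $|b|$. Quantitative smoothness of the domain is then read off from the outer factor $R$.

We study *two* solutions driven by the same noise, and likewise read off smoothness from the outer factor. We need only the Neumann series for the resolvent, which corresponds to (1.4) at the endpoints $p=1$ and $p=\infty$; the latter is also the series used in [2]. Applying the resolvent to $b$ itself gives a Zvonkin change of variables that is close to the identity in $C^{1,3/4}$, although $b\notin L^2_{\rm loc}$.

In these variables the $L^2$ mass of $b$ acts as a Lyapunov exponent. Let $E_N$ be the mass carried by scales above $2^{-N}$. Two solutions at distance $2^{-N}$ are more likely to double their distance than to halve it, and one of the two happens in a time of order $1/E_N$. If $\sum 1/E_N<\infty$, they separate from distance zero in finite time.

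Shear flows also appear in [7], and a positive Lyapunov exponent in [16]. The separation resembles the splitting of trajectories in [15].

## 2. The resolvent and the law of one solution

Let $R_\lambda=(\lambda-\frac12\Delta)^{-1}$, with kernel $G_\lambda$. For a suitable $c_d$,
$$\sqrt\lambda\, G_\lambda(x)+|\nabla G_\lambda(x)|\le K_\lambda(x):=c_d|x|^{1-d}e^{-\sqrt\lambda|x|}.$$
Put $\kappa_\lambda(g)=\sup_x (K_\lambda*|g|)(x)$. Then $g\in\mathcal K$ if and only if $\kappa_\lambda(g)\to0$ as $\lambda\to\infty$, and in that case $R_\lambda g\in C^1_b$. Also $\kappa_\lambda(g)\le C_\lambda\|g\|_{d+1}$, and mollification does not increase $\kappa_\lambda$.

Throughout this section $b\in\mathcal K$ and $\kappa_\lambda(b)\le1/4$. For $g\in\mathcal K$ define
$$\tilde g=\sum_{n\ge0}(b\cdot\nabla R_\lambda)^ng,\qquad \Theta_\lambda g=R_\lambda\tilde g .$$
This is the expansion of (1.4).

**Lemma 2.1.** The function $v=\Theta_\lambda g$ lies in $C_b^1$ and satisfies $\tilde g=g+b\cdot\nabla v$. Moreover
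$$|\tilde g|\le|g|+2\kappa_\lambda(g)|b|,\qquad \sqrt\lambda\|v\|_\infty,\ \|\nabla v\|_\infty\le2\kappa_\lambda(g),\qquad \|v\|_1\le2\lambda^{-1}\|g\|_1 .$$

*Proof.* We have $|b\cdot\nabla R_\lambda g|\le|b|\,(K_\lambda*|g|)\le\kappa_\lambda(g)|b|$. So $b\cdot\nabla R_\lambda$ has norm at most $1/4$ for $\kappa_\lambda$ and, by Fubini's theorem, on $L^1$. Sum the series. ∎

**Lemma 2.2.** Let $X$ be any solution of (1.1), with any initial law, and let $g\in\mathcal K$. Then
$$\mathbb E\int_0^\infty e^{-\lambda t}|g(X_t)|\,dt\le2\lambda^{-1/2}\kappa_\lambda(g), \tag{2.1}$$
and for $v=R_\lambda g$,
$$dv(X)=(\lambda v-g+b\cdot\nabla v)(X)\,dt+\nabla v(X)\cdot dW. \tag{2.2}$$
Consequently, for $v=\Theta_\lambda g$,
$$dv(X)=(\lambda v-g)(X)\,dt+\nabla v(X)\cdot dW. \tag{2.3}$$
From every $x$ a solution exists. The joint law $P_x$ of $(X,W)$ is unique and weakly continuous in $x$.

*Proof.* Let $\tau_n$ be the time at which $\int_0^t|b(X_s)|ds$ reaches $n$. Put $\mu_n(g)=\mathbb E\int_0^{\tau_n}e^{-\lambda t}g(X_t)dt$. For $g\in C_b^\infty$, (2.2) is Itô's formula, and for $g\ge0$ it gives
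$$\mu_n(g)\le\kappa_\lambda(g)\big(\lambda^{-1/2}+\mu_n(|b|)\big).$$
Since $\mu_n(|b|)\le n$ and $\kappa_\lambda(g)\le C\|g\|_{d+1}$, the measure $\mu_n$ is absolutely continuous. The inequality therefore extends to bounded Borel $g\ge0$ by mollification, and to all Borel $g\ge0$ by monotone convergence. Taking $g=|b|$ gives $\mu_n(|b|)\le\lambda^{-1/2}/3$. This proves (2.1).

Formula (2.2) extends by mollification and then truncation. At each step $R_\lambda g_n$ and $\nabla R_\lambda g_n$ converge pointwise and boundedly, and (2.1) justifies dominated convergence.

By (2.3), for bounded continuous $g$ and all large $\lambda$,
$$\mathbb E\Big[\int_0^\infty e^{-\lambda t}g(X_{s+t})\,dt\,\Big|\,\mathcal F_s\Big]=\Theta_\lambda g(X_s).$$
Uniqueness of Laplace transforms now determines the finite-dimensional laws of $X$ by induction. Equation (1.1) expresses $W$ in terms of $X$, so $P_x$ is unique.

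We prove existence and continuity together. Let $(X^n,W^n)$ solve the equation with drift $b_n$ from $x_n\to x$. For existence take $b_n=b1_{|b|\le n}$, where Girsanov's theorem supplies solutions. For continuity take $b_n=b$. Estimate (2.1) holds uniformly in $n$. In particular, $\sup_{s\le t}|X_s^n|$ is bounded in probability.

Splitting the kernel at a small radius shows that $\kappa_\lambda(b1_{B_R}1_{|b|>M})\to0$ as $M\to\infty$. So for any $R,\delta>0$ there is $\beta\in C_c$ with $\kappa_\lambda(b1_{B_R}-\beta)<\delta$, and the same bound holds with $b_n$ in place of $b$ for large $n$. By (2.1), the drift integrals are thus approximated in probability, uniformly for large $n$, by the uniformly Lipschitz processes $\int_0^\cdot\beta(X^n_s)ds$. This gives tightness.

Any limit $(X,W)$ inherits (2.1), first for continuous $g$ and then as above for all $g$. The same approximation therefore applies to the limit and shows that it satisfies (1.1). Independence of the increments of $W$ from the past of $(X,W)$ also passes to the limit. ∎

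Bass and Chen define the drift term as a limit along mollifications $b_n$ of $b$. For periodic $b\in\mathcal K$ we have $\kappa_\lambda(b_n-b)\to0$. So by (2.1) the process above is theirs.

For (1.3) with continuous $\sigma:\mathbb R\to[1,2]$, weak existence and uniqueness follow from Stroock–Varadhan [18]. Again $W$ is a functional of $X$. Hence $(X,W)$ solves a well-posed martingale problem with bounded continuous coefficients, and $P_x$ is continuous in $x$.

For either equation, define the Yamada–Watanabe coupling
$$Q_{x,y}(dX,dY,dW)=P_x(dX\mid W)\,P_y(dY\mid W)\,\mathbb W(dW),$$
where $\mathbb W$ is Wiener measure. Under $Q_{x,y}$, the processes $X$ and $Y$ are solutions in a common filtration, driven by the same Brownian motion [8, §5.3.D].

**Lemma 2.3.** $Q_{x,y}$ is weakly continuous in each variable separately, and hence Borel in $(x,y)$.

*Proof.* Let $y_n\to y$. The marginals of $Q_{x,y_n}$ are tight. For bounded continuous $F,G,H$, the integral of $F(X)G(Y)H(W)$ equals $\int G(Y)\hat F(W)H(W)\,dP_{y_n}$, where $\hat F(W)=\int F(X)P_x(dX\mid W)$. Approximate $\hat F$ in $L^1(\mathbb W)$ by bounded continuous functions. The error is uniform in $n$, because the law of $W$ is fixed. ∎

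## 3. The profile

For integers $k\ge100$ we use one of two choices of parameters.

- **(A)** $a_k=\log k$ and $m_k=\lfloor k/\log k\rfloor$.
- **(B)** Fix an integer $M\ge2$. Put $m_k=0$. Put $a_k=\sqrt k$ if $k$ is an $M$-th power, and $a_k=0$ otherwise.

Let $E_N=\sum_{k\le N}a_k^2$. For large $N$ this is of order $N\log^2N$ in case (A) and of order $N^{1+1/M}$ in case (B). In both cases
$$a_k\le\sqrt k,\qquad E_N/N\to\infty,\qquad \sum_{N\ \rm large}1/E_N<\infty. \tag{3.1}$$

Set $H_k=a_k2^{m_k}$ and $\ell_k=2^{2m_k-k}$, so that $2^{-k}\le\ell_k\le2^{-k/2}$. With the Haar function $\mathfrak h=1_{[0,1/2)}-1_{[1/2,1)}$, define
$$f_k(t)=H_k\sum_{j\in\mathbb Z}\mathfrak h\big(2^k(t-j\ell_k)\big),\qquad h_k(t)=\int_0^tf_k,\qquad h=\sum_kh_k .$$
Write $f_{\le N}=\sum_{k\le N}f_k$ and $h_{>N}=\sum_{k>N}h_k$.

The functions $f_k$ and $h_k$ have period $\ell_k$, and
$$0\le h_k\le2^{-k}|f_k|,\qquad \|f_k\|_{L^p(0,1)}=a_k2^{m_k(1-2/p)}.$$
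On every dyadic interval of length $2^{-k}$, the function $f_k$ has integral zero and all $f_j$ with $j<k$ are constant. So the $f_k$ are orthogonal in $L^2(0,1)$, and $\|f_{\le N}\|_{L^2(0,1)}^2=E_N$.

We will use two elementary facts.

- **(P1)** For each $\alpha>0$ we have $H_k\le C_\alpha2^{\alpha k}$. Since $\ell_k>r$ forces $2^k<r^{-2}$, it follows that $\sum_{k:\ell_k>r}H_k\le C_\alpha r^{-\alpha}$ for each $\alpha>0$.
- **(P2)** If $g\ge0$ has a period at most $r$, then $\langle g\rangle_{x,r}$ is at most twice the mean of $g$ over a period.

For $A\ge0$ and functions on $\mathbb R$ or $\mathbb R^2$, define the translation-invariant norm
$$\|g\|_{(A)}=\sup_{x,\ r>0}\frac{\langle|g|^2\rangle_{x,r}^{1/2}}{\sqrt A+r^{-1/4}} .$$
Regarding a function of one variable as a function on the plane increases this norm by at most a constant factor.

**Lemma 3.1.** The following hold with $C$ independent of $N$.

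(a) $\|f_{\le N}\|_{(E_N)}\le C$ and $\|2^Nh_{>N}\|_{(N)}\le C$.

(b) There is a bounded $g_N\ge0$ with $\|g_N\|_{(N)}\le C$ such that, for $|s-t|\le4\cdot2^{-N}$,
$$|h(s)-h(t)-f_{\le N}(t)(s-t)|\le2^{-N}\big(g_N(s)+g_N(t)\big).$$

(c) There is $\varphi_N\in C^{1,1}(\mathbb R)$ with $\frac12\varphi_N''=f_{\le N}^2-E_N$ and $|\varphi_N|+|\varphi_N'|\le C$.

*Proof.* (a) Fix $r$, and split each sum according to whether $\ell_k>r$. By (P1), the terms with $\ell_k>r$ contribute at most $Cr^{-1/4}$. The remaining terms have a common dyadic period at most $r$, so (P2) applies to their sum. For $f_{\le N}$, that sum has $L^2(0,1)$ norm at most $\sqrt{E_N}$ by orthogonality. For $2^Nh_{>N}$, its norm is at most $\sum_{k>N}2^{N-k}a_k\le C\sqrt N$.

(b) For $k\le N$, let $U_k$ be the closed $4\cdot2^{-N}$-neighbourhood of the jumps of $f_k$. Then
$$|h_k(s)-h_k(t)-f_k(t)(s-t)|\le8\cdot2^{-N}H_k1_{U_k}(t).$$
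There are at most three jumps per period, so $\|H_k1_{U_k}\|_{L^2(0,1)}^2\le24a_k^22^{k-N}$. The sum over $k\le N$ of the norms $\|H_k1_{U_k}\|_{L^2(0,1)}$ is therefore at most $C\sqrt N$. Take
$$g_N=2^Nh_{>N}+8\sum_{k\le N}H_k1_{U_k}$$
and argue as in (a).

(c) We have
$$f_{\le N}^2-E_N=\sum_{k\le N}(f_k^2-a_k^2)+2\sum_{k\le N}f_{\le k-1}f_k .$$
Here $|\int_0^t(f_k^2-a_k^2)|\le a_k^2\ell_k$, and
$$\Big|\int_0^tf_{\le k-1}f_k\Big|=|f_{\le k-1}(t)h_k(t)|\le2^{-k}H_k\sum_{j<k}H_j .$$
Both bounds are summable in $k$. So $\Psi(t)=2\int_0^t(f_{\le N}^2-E_N)$ is 1-periodic and bounded uniformly in $N$. Take $\varphi_N(t)=\int_0^t\big(\Psi-\int_0^1\Psi\big)$. ∎

**Lemma 3.2.** In case (A), the series $f=\sum f_k$ converges a.e. and in $L^p(0,1)$ for $p<2$, and $h'=f$. For $1\le p<2$, $\alpha>0$ and $\gamma>1$,
$$\langle|f|^p\rangle_{x,r}^{1/p}\le C_{p,\alpha}(1+r^{-\alpha}),\qquad\int_0^1\frac{f^2}{\log^\gamma(e+|f|)}<\infty. \tag{3.2}$$
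In particular $h$ is Hölder continuous of every order below one.

In case (B), $|h(s)-h(t)|\le C|s-t|\log^{1/2+1/M}(1/|s-t|)$ for $|s-t|\le1/2$.

*Proof.* In case (A), $\sum_k\|f_k\|_{L^p(0,1)}<\infty$ for $p<2$. The first bound in (3.2) follows from (P1) and (P2).

For the second bound we may assume $\gamma\le2$, so that $t^2/\log^\gamma(e+t)$ is increasing. The set $\{f_k\ne0\}\cap[0,1]$ has measure $4^{-m_k}$, which is summable. So almost every point with $f\ne0$ has a last index $k$ with $f_k\neq0$. Among the indices $j\le k$, each value of $m_j$ occurs at most $C\log k$ times. At such a point, therefore,
$$|f|\le\sum_{j\le k}H_j\le C2^{m_k}\log^2k .$$
The integral is at most $C\sum_k m_k^{-\gamma}\log^4k<\infty$.

In case (B), if $|s-t|\le2^{-N}$, then
$$|h(s)-h(t)|\le2^{-N}\sum_{k\le N}a_k+\sum_{k>N}2^{-k}a_k\le C2^{-N}N^{1/2+1/M}.\qquad∎$$

We set $f=0$ on the null set where its series diverges.

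## 4. An averaging lemma

For $z\in\mathbb R^2$ put
$$\rho(z)=(z_1^4+z_1^2z_2^2+z_2^4)^{1/4},\qquad V=4\log\rho,\qquad \mathcal A=\tfrac12\big(z_2^2\partial_1^2+z_1^2\partial_2^2\big).$$
Then $\rho(z)\le|z|\le1.1\,\rho(z)$. With $s=z_1^2$ and $t=z_2^2$, differentiation gives, for $z\neq0$,
$$2\mathcal AV=\frac{2(s^2-t^2)^2+6st(s^2+t^2)}{(s^2+st+t^2)^2}\ge1. \tag{4.1}$$
Indeed, the numerator minus the denominator is $s^4+t^4+4st(s^2+t^2)-7s^2t^2\ge3s^2t^2$.

**Lemma 4.1.** There are absolute constants $\eta_0>0$, $p_0\in(\frac12,1)$ and $C_0$ with the following property.

Let $\lambda\ge1$ and $\eta\le\eta_0$. Let $\xi$ be a planar Itô process with $\rho(\xi_0)=1$, and let $T$ be the exit time of $\rho(\xi)$ from $(\frac12,2)$. Suppose that on $[0,T]$
$$d\xi=\mu\,dt+(D+\mathcal E)\,d\widetilde W,\qquad D={\rm diag}(q_1\xi^2,\;q_2\xi^1),$$
where $\widetilde W$ is a planar Brownian motion and superscripts denote coordinates. Suppose also that there are real Itô processes $\chi_1,\chi_2$ with
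$$d\chi_i=(q_i^2-\lambda+\theta_i)\,dt+\beta_i\cdot d\widetilde W .$$
Assume $|\mu|,|\chi_i|,|\beta_i|\le\eta$ on $[0,T]$. Assume that for every $t\ge0$, with $\tau=T\wedge t$ and $\Lambda=1+\lambda\mathbb E\tau$,
$$\mathbb E\int_0^\tau|\mathcal E|^2ds\le\eta^2\Lambda,\qquad\mathbb E\int_0^\tau|\theta_i|\,ds\le\eta\Lambda .$$
Then $\mathbb ET\le C_0/\lambda$ and $\mathbb P(\rho(\xi_T)=2)\ge p_0$.

*Proof.* Take $\eta_0\le1$. The equation for $\chi_i$ gives $\mathbb E\int_0^\tau q_i^2ds\le4\Lambda$. Hence, with $\Sigma=D+\mathcal E$,
$$\mathbb E\int_0^\tau\big(1+|D|^2+|\Sigma|^2\big)ds\le C\Lambda. \tag{4.2}$$
In particular, all stochastic integrals below have mean zero.

Let $F$ be smooth on $\mathbb R^2\setminus\{0\}$. We claim that
$$\Big|\mathbb E\Big[F(\xi_\tau)-F(\xi_0)-\lambda\int_0^\tau\mathcal AF(\xi_s)\,ds\Big]\Big|\le C_F\,\eta\Lambda. \tag{4.3}$$
Put $F_1=\frac12z_2^2\partial_1^2F$ and $F_2=\frac12z_1^2\partial_2^2F$. By Cauchy–Schwarz, $\mathbb E\int_0^\tau(|D||\mathcal E|+|\mathcal E|^2)ds\le C\eta\Lambda$. Itô's formula therefore gives
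$$\mathbb E[F(\xi_\tau)-F(\xi_0)]=\sum_i\mathbb E\int_0^\tau q_i^2F_i(\xi)\,ds+O(\eta\Lambda).$$

Next apply the product rule to $\chi_iF_i(\xi)$, which is bounded by $C_F\eta$. Its drift is $(q_i^2-\lambda)F_i(\xi)$ plus terms bounded by
$$C_F\big(|\theta_i|+|\chi_i|(|\mu|+|\Sigma|^2)+|\beta_i||\Sigma|\big).$$
By (4.2) and the hypotheses, $\mathbb E\int_0^\tau(q_i^2-\lambda)F_i(\xi)ds=O(\eta\Lambda)$. Since $F_1+F_2=\mathcal AF$, this proves (4.3).

Let $L=4\log2$, so that $V(\xi_0)=0$ and $|V(\xi_\tau)|\le L$. By (4.1) and (4.3),
$$L\ge\mathbb EV(\xi_\tau)\ge\tfrac12\lambda\mathbb E\tau-C\eta(1+\lambda\mathbb E\tau). \tag{4.4}$$
If $C\eta\le1/4$, this gives $\lambda\mathbb E\tau\le4L+1$. Letting $t\to\infty$ yields $\lambda\mathbb ET\le4L+1$. So (4.3) and (4.4) hold with $\tau=T$, and $\Lambda$ is bounded.

Now $V(\xi_T)=\pm L$. Taking $F=V^2$ in (4.3) gives $L^2\le C\lambda\mathbb ET+C\eta$. For small $\eta$ it follows that $\lambda\mathbb ET\ge c$, with an absolute $c>0$. Decreasing $\eta_0$ once more, (4.4) gives
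$$L\big(2\mathbb P(\rho(\xi_T)=2)-1\big)=\mathbb EV(\xi_T)\ge c/4.\qquad∎$$

## 5. Two solutions at one scale

Let $d=2$, and let $\varepsilon>0$ be small. We treat two equations.

- **Diffusion case:** (1.3) with $\sigma=1+\varepsilon h$, for choice (A) or (B).
- **Drift case:** (1.1) with choice (A) and the divergence-free field
$$b(x)=-\tfrac\varepsilon2\big(f(x_2),\,f(x_1)\big). \tag{5.1}$$

Put $\lambda_N=\varepsilon^2E_N$. By (3.1), there is $N_0=N_0(\varepsilon)\geq100$ such that $\lambda_N\ge N$ for all $N\ge N_0$.

**Proposition 5.1.** In each case, for sufficiently small $\varepsilon$, there is a map $\Phi={\rm id}+u$ with ${\rm Lip}(u)\le1/4$ and the following property.

Let $X,Y$ be solutions driven by the same Brownian motion, possibly with random initial points. Put $\zeta=\Phi(Y)-\Phi(X)$, and suppose that $\rho(\zeta_0)=2^{-N}$ with $N\ge N_0$. Then the first time $T$ at which $\rho(\zeta)$ has doubled or halved satisfies
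$$\mathbb ET\le C_0/\lambda_N,\qquad\mathbb P\big(\rho(\zeta_T)=2^{-N+1}\big)\ge p_0 .$$

*Proof.* Constants $C$ in this proof do not depend on $\varepsilon$ or $N$. Write $\lambda=\lambda_N$ and $\|\cdot\|_*=\|\cdot\|_{(\lambda)}$. Lemma 3.1 gives
$$\|1\|_*+\|\varepsilon f_{\le N}\|_*+\|2^Nh_{>N}\|_*+\|g_N\|_*\le C. \tag{5.2}$$
We verify the hypotheses of Lemma 4.1 with $\eta=C\varepsilon$, $\xi=2^N\zeta$, and
$$q_1=\varepsilon f_{\le N}(X^2),\quad q_2=\varepsilon f_{\le N}(X^1),\quad\chi_1=\varepsilon^2\varphi_N(X^2),\quad\chi_2=\varepsilon^2\varphi_N(X^1).$$

In both cases we will have ${\rm Lip}(u)\le C\varepsilon$. For small $\varepsilon$ this gives $|Y-X|\le4\cdot2^{-N}$ and $|2^N(Y-X)-\xi|\le C\varepsilon$ on $[0,T]$. By Lemma 3.1(b),
$$\big|2^N\varepsilon\big(h(Y^2)-h(X^2)\big)-q_1\xi^2\big|\le\varepsilon\big(g_N(X^2)+g_N(Y^2)+C|q_1|\big). \tag{5.3}$$

Itô's formula holds for $C^{1,1}$ functions of one variable, by the Itô–Tanaka and occupation formulas. Writing $[\,\cdot\,]$ for quadratic variation, we get
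$$d\chi_1=(q_1^2-\lambda)\,d[X^2]+\varepsilon^2\varphi_N'(X^2)\,dX^2. \tag{5.4}$$
Both (5.3) and (5.4) also hold with the coordinates exchanged. Clearly $|\chi_i|\le C\varepsilon^2$.

We will also need the occupation estimate
$$\mathbb E\int_0^\tau g(X_s)^2ds\le C\|g\|_*^2\,(1+\lambda\mathbb E\tau) \tag{5.5}$$
for bounded stopping times $\tau$, and the same estimate for $Y$.

**Diffusion case.** Take $u=0$ and $\widetilde W=W$, so that $\mu=0$. We need (5.5) only for bounded functions $g$ of one coordinate.

Let $v$ be the convolution of $g^2$ with $(2\lambda)^{-1/2}e^{-\sqrt{2\lambda}|t|}$. Then $v\in C^{1,1}$ and $\lambda v-\frac12v''=g^2$. Summing over intervals of length $\lambda^{-1/2}$ gives $0\le v\le C\|g\|_*^2$. Since $1\le d[X^i]/dt\le1+C\varepsilon$, Itô's formula for $v(X^i)$ yields (5.5).

Now (5.2), (5.3) and (5.5) give $\mathbb E\int_0^\tau|\mathcal E|^2ds\le C\varepsilon^2\Lambda$. By (5.4), $|\beta_i|\le C\varepsilon^2$ and $|\theta_i|\le C\varepsilon(q_i^2+\lambda)$. By (5.2) and (5.5), $\mathbb E\int_0^\tau|\theta_i|ds\le C\varepsilon\Lambda$. So Lemma 4.1 applies.

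**Drift case.**

*Step 1: the occupation estimate.* In the plane,
$$|y|^{-1}e^{-\sqrt\lambda|y|}\le2\int_{|y|}^\infty r^{-2}e^{-\sqrt\lambda r/2}dr .$$
Hence, for any positive value of $\lambda$,
$$\kappa_\lambda(g)\le C\sup_x\int_0^\infty e^{-\sqrt\lambda r/2}\langle|g|\rangle_{x,r}\,dr. \tag{5.6}$$
By (3.2),
$$\langle|b|\rangle_{x,r}\le C\varepsilon(1+r^{-1/4}). \tag{5.7}$$
So $b\in\mathcal K$, and $\kappa_\lambda(b)\le\kappa_1(b)\le C\varepsilon\le1/4$ for small $\varepsilon$.

If $\|g\|_*<\infty$, then (5.6) shows that $g^2\in\mathcal K$ and $\kappa_\lambda(g^2)\le C\sqrt\lambda\|g\|_*^2$. By Lemma 2.1, $\|\Theta_\lambda(g^2)\|_\infty\le C\|g\|_*^2$. Now (2.3) gives (5.5).

*Step 2: the change of variables.* Let $u=\Theta_1b$, taken componentwise. Then $u=R_1\tilde b$ with $|\tilde b|\le C|b|$, and $\|u\|_\infty+\|\nabla u\|_\infty\le C\varepsilon$.

The outer factor $R_1$ gives more smoothness. We have $|\nabla^jG_1(y)|\le C|y|^{-j}e^{-|y|}$ for $j=1,2$. For $|x-x'|=\delta\le1$, split the convolution at distance $2\delta$ from $x$ and use (5.7):
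$$|\nabla u(x)-\nabla u(x')|\le C\varepsilon\int_0^{3\delta}r^{-1/4}dr+C\varepsilon\delta\int_\delta^\infty(1+r^{-1/4})e^{-r/4}\frac{dr}r\le C\varepsilon\delta^{3/4}.$$
Thus $\|\nabla u\|_{C^{3/4}}\le C\varepsilon$. By (2.3),
$$d\zeta=\big(u(Y)-u(X)\big)dt+\big(\nabla u(Y)-\nabla u(X)\big)dW. \tag{5.8}$$

*Step 3: the leading part of $u$.* Choose $U$ with $U'=\varepsilon h$, and write
$$u(x)=\big(U(x_2),U(x_1)\big)+w(x). \tag{5.9}$$
Then $\|\nabla w\|_{C^{3/4}}\le C\varepsilon$. Applying $\frac12\Delta$ to the first term on the right of (5.9) gives $-b$. Since $\frac12\Delta u=u-b-b\cdot\nabla u$, we obtain, in distributions,
$$\tfrac12\Delta w_j=u_j-b\cdot\nabla u_j .$$

Write $\delta_zg=g(\cdot+z)-g$. We claim that
$$\|\delta_z\nabla w\|_*\le C\varepsilon2^{-N}\qquad(|z|\le8\cdot2^{-N}). \tag{5.10}$$
With $\nabla^\perp=(-\partial_2,\partial_1)$, split $b=b_N+\nabla^\perp\psi$, where
$$b_N=-\tfrac\varepsilon2\big(f_{\le N}(x_2),f_{\le N}(x_1)\big),\qquad\psi=\tfrac\varepsilon2\big(h_{>N}(x_2)-h_{>N}(x_1)\big).$$
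By (5.2), $\|b_N\|_*\le C$ and $\|\psi\|_*\le C2^{-N}$.

Since $\psi\in W^{1,1}_{\rm loc}$ and $u_j\in C^1$, we have $-\nabla^\perp\psi\cdot\nabla u_j={\rm div}(\psi\nabla^\perp u_j)$, as one sees by mollifying $u_j$. Hence $\frac12\Delta\delta_zw_j={\rm div}\,J$, where
$$J=z\int_0^1(u_j-b_N\cdot\nabla u_j)(\cdot+sz)\,ds+\delta_z(\psi\nabla^\perp u_j).$$
Because $|u|+|\nabla u|\le C\varepsilon$, Minkowski's inequality gives $\|J\|_*\le C\varepsilon2^{-N}$.

Caccioppoli's inequality for the $C^1$ function $\delta_zw_j$ reads
$$\langle|\nabla\delta_zw_j|^2\rangle_{x,r}\le C\langle|J|^2\rangle_{x,2r}+Cr^{-2}\Big(\operatorname*{osc}_{B_{2r}(x)}\delta_zw_j\Big)^2 .$$
Since $\delta_zw_j=\int_0^1z\cdot\nabla w_j(\cdot+sz)ds$, the oscillation is at most $C\varepsilon|z|r^{3/4}$. So the last term is at most $C\varepsilon^24^{-N}r^{-1/2}$. This proves (5.10).

Let $\Gamma(x)$ be the mean of $\varepsilon^{-1}2^N|\delta_z\nabla w(x)|$ over $|z|\le8\cdot2^{-N}$. Then $\|\Gamma\|_*\le C$. If $|x-y|\le4\cdot2^{-N}$, averaging the triangle inequality over an intermediate point in $B_{4\cdot2^{-N}}(x)$ gives
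$$2^N|\nabla w(x)-\nabla w(y)|\le4\varepsilon\big(\Gamma(x)+\Gamma(y)\big). \tag{5.11}$$

*Step 4: conclusion.* Take $\widetilde W=(W^2,W^1)$. By (5.8) and (5.9),
$$d\xi^1=\mu^1dt+2^N\varepsilon\big(h(Y^2)-h(X^2)\big)d\widetilde W^1+2^N\big(\nabla w_1(Y)-\nabla w_1(X)\big)\cdot dW,$$
and symmetrically for $\xi^2$. On $[0,T]$ we have $|\mu|=2^N|u(Y)-u(X)|\le C\varepsilon$.

By (5.3) and (5.11), $|\mathcal E|\le C\varepsilon(G(X)+G(Y))$, where
$$G(x)=\Gamma(x)+\sum_{i=1}^2\big(g_N(x_i)+\varepsilon|f_{\le N}(x_i)|\big).$$
Since $\|G\|_*\le C$, estimate (5.5) gives $\mathbb E\int_0^\tau|\mathcal E|^2ds\le C\varepsilon^2\Lambda$.

Finally, (5.4) gives $|\beta_i|\le C\varepsilon^2$ and $|\theta_i|\le C\varepsilon^2|b(X)|$. By (5.7), $\||b|^{1/2}\|_*\le C$. So (5.5) gives $\mathbb E\int_0^\tau|\theta_i|ds\le C\varepsilon^2\Lambda$, and Lemma 4.1 applies. ∎

## 6. Proofs of Theorems 1 and 3

Fix $\varepsilon\le1$ as in Proposition 5.1, with $\varepsilon h\le1$. We show that both equations of Section 5 are purely weak. Weak existence and uniqueness were established in Section 2.

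Fix $x\in\mathbb R^2$ and integers $m>n\ge N_0$. The map $\Phi$ is a bi-Lipschitz bijection. Put
$$y_m=\Phi^{-1}\big(\Phi(x)+(2^{-m},0)\big).$$
Then $y_m\to x$, and under $Q_{x,y_m}$ we have $\rho(\zeta_0)=2^{-m}$.

**The walk across scales.** Let $S_0=0$. Let $S_{j+1}$ be the first time after $S_j$ at which $\rho(\zeta)$ has doubled or halved. Write $\rho(\zeta_{S_j})=2^{-\nu_j}$, and stop at $j_*=\inf\{j:\nu_j=n\}$.

Apply Proposition 5.1 to the solutions shifted by $S_j$ and conditioned on events of $\mathcal F_{S_j}$. Inductively the times $S_j$ are finite, and on $\{j<j_*\}$,
$$\mathbb E[S_{j+1}-S_j\mid\mathcal F_{S_j}]\le C_0/\lambda_{\nu_j},\qquad\mathbb P(\nu_{j+1}=\nu_j-1\mid\mathcal F_{S_j})\ge p_0 .$$
The process $\nu_j+(2p_0-1)j$, stopped at $j_*$, is a nonnegative supermartingale. Hence $j_*<\infty$ a.s.

Fix a level $N>n$. Put $\vartheta=(1-p_0)/p_0$ and $\phi(k)=\min(1,\vartheta^{N-k})$. The function $\phi$ is nondecreasing, takes values in $[0,1]$, and satisfies
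$$p_0\phi(k-1)+(1-p_0)\phi(k+1)=\phi(k)-(2p_0-1)1_{k=N}.$$
So $\phi(\nu_j)$ is a supermartingale up to $j_*$, whose conditional mean drops by at least $2p_0-1$ at each visit to $N$. The expected number of such visits is therefore at most $1/(2p_0-1)$. It follows that
$$\mathbb ES_{j_*}\le t_n:=\frac{C_0}{2p_0-1}\sum_{N>n}\frac1{\lambda_N}.$$
This bound does not depend on $m$, and $t_n\to0$ by (3.1).

**Passing to a common starting point.** At time $S_{j_*}$ we have $|Y-X|\ge2^{-n-1}$. For each $t>0$, Markov's inequality gives
$$Q_{x,y_m}\Big(\sup_{s\le t}|X_s-Y_s|\ge2^{-n-1}\Big)\ge1-t_n/t .$$
The event is closed. By Lemma 2.3 and the portmanteau theorem, the same bound holds for $Q_{x,x}$. Letting $n\to\infty$, we obtain
$$Q_{x,x}\big(X=Y\text{ on }[0,t]\big)=0 .$$
Under $Q_{x,x}$, the paths $X$ and $Y$ are conditionally independent and identically distributed given $W$. So this probability is the expected sum of the squared masses of the atoms of the conditional law of $X|_{[0,t]}$. That law is therefore a.s. atomless, and both equations are purely weak.

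**Theorem 3** now follows from Lemma 3.2. For the first assertion use choice (B) with $1/2+1/M\le\gamma$. For the second use choice (A).

**Theorem 1** for $d=2$ follows with $b$ as in (5.1), since properties 1 and 2 come from (3.2). For $d>2$, take
$$b(x)=-\tfrac\varepsilon2\big(f(x_2),f(x_1),0,\dots,0\big).$$
Properties 1 and 2 persist. By Lemma 2.2, the unique weak solution is the planar one together with $d-2$ independent Brownian coordinates. So property 3 persists too. ∎

## 7. Proof of Theorem 2

### Part 1

We use the logarithmic functional of Crippa–De Lellis [5], as adapted to Itô equations by Champagnat–Jabin [4].

Let $X,Y$ be solutions with the same $W$, and with $X_0=Y_0$ standard Gaussian. Fix $t,R>0$ and a large $\lambda$. By (2.3) and the $L^1$ bound in Lemma 2.1, for bounded $\phi\ge0$,
$$\mathbb E\int_0^t\phi(X_s)\,ds\le e^{\lambda t}\,\mathbb E\,\Theta_\lambda\phi(X_0)\le C\|\phi\|_1. \tag{7.1}$$
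This extends to all Borel $\phi\ge0$ by monotone convergence, and it also holds for $Y$.

Let $b_R=b1_{B_R}$. Apply Lemma 2.1 with $b_R$ as both the drift and the right-hand side. For large $\lambda$ this gives $u=R_\lambda g$ with
$$g=b_R+b_R\cdot\nabla u,\qquad|g|\le C|b_R|,\qquad{\rm Lip}(u)\le\tfrac12 .$$
Put $\zeta=Y+u(Y)-X-u(X)$, so that $|\zeta|\ge|Y-X|/2$. Let $\tau$ be the minimum of $t$ and the first time at which $X$ or $Y$ is outside $B_R$. By (2.2), on $[0,\tau]$,
$$d\zeta=\lambda\big(u(Y)-u(X)\big)ds+\big(\nabla u(Y)-\nabla u(X)\big)dW .$$

For $M>1$, split $\nabla u=A_1+A_2$, where
$$A_1=\nabla R_\lambda(g1_{|b|\le M}),\qquad A_2=\nabla R_\lambda(g1_{|b|>M}).$$
By Plancherel's theorem, the hypothesis on $b$, and dominated convergence,
$$\|\nabla A_1\|_2^2\le C\int_{B_R}|b|^21_{|b|\le M}=o(\log M)\qquad(M\to\infty).$$
Since $\|A_2\|_\infty\le\kappa_\lambda(g)$ and $b\in L^{3/2}(B_R)$,
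$$\|A_2\|_2^2\le\|A_2\|_\infty\|A_2\|_1\le C\int_{B_R}|b|1_{|b|>M}\le CM^{-1/2}.$$

The function $A_1$ is continuous and lies in $W^{1,2}$. With $\mathcal M$ the Hardy–Littlewood maximal operator, we therefore have, for all $x,y$,
$$|A_1(x)-A_1(y)|\le C|x-y|\big(\mathcal M|\nabla A_1|(x)+\mathcal M|\nabla A_1|(y)\big).$$

The function $\log(1+|z|^2/\delta^2)$ has gradient bounded by $2|z|/(\delta^2+|z|^2)$ and Hessian bounded by $C/(\delta^2+|z|^2)$. Itô's formula, (7.1) and the $L^2$ boundedness of $\mathcal M$ give
$$\mathbb E\log\big(1+|\zeta_\tau|^2/\delta^2\big)\le C\big(1+\|\nabla A_1\|_2^2+\delta^{-2}\|A_2\|_2^2\big).$$
With $M=\delta^{-4}$, the right side is $o(\log(1/\delta))$ as $\delta\to0$. Hence $\zeta_\tau=0$ a.s. Since $t$ and $R$ are arbitrary, $X=Y$.

Apply this to the Gaussian mixture of the couplings $Q_{x,x}$. It follows that $Q_{x,x}(X=Y)=1$ for a.e. $x$. For such $x$, the law $P_x(\cdot\mid W)$ is a point mass. So $X$ is a function of $W$, and this function is adapted by the Yamada–Watanabe argument [8, §5.3.D]. Every solution from $x$ has joint law $P_x$, so every solution is this same function of its Brownian motion. This proves Part 1.

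### Part 2

We reduce to Part 1 by removing a set of small capacity.

Fix an integer $R$. Choose $M_j$ with $\|b_R1_{|b|>M_j}\|_2\le4^{-j}$, and put
$$w=(1-\Delta)^{-1/2}\sum_{j\ge1}2^j|b_R|1_{|b|>M_j},$$
defined pointwise by convolution with the Bessel kernel. Then $w$ is lower semicontinuous and lies in $W^{1,2}$. Let $F=F_{R,n}$ be the compact set $\{w\le n\}\cap\overline{B_R}$.

*The drift $b1_F$ lies in $\mathcal K$.* We may assume $F\neq\emptyset$. Given $x$, let $x'$ be a nearest point of $F$. Then $|x'-y|\le2|x-y|$ for all $y\in F$. The Bessel kernel is at least $c|y|^{1-d}$ for $|y|\le2$. So for $r\le1$,
$$\int_{B_r(x)\cap F}|x-y|^{1-d}|b(y)|\,dy\le CM_jr+C2^{-j}w(x')\le CM_jr+C2^{-j}n .$$
Let $r\to0$ and then $j\to\infty$. Thus Part 1 applies to each of the countably many drifts $b1_{F_{R,n}}$.

*These sets exhaust the paths.* The open set $\{w>n\}$ has capacity at most $C\|w\|_{W^{1,2}}^2/n^2$. Let $\tau_n$ be its hitting time by Brownian motion. The function $x\mapsto\mathbb E_xe^{-\tau_n}$ is its equilibrium potential, whose squared $L^2$ norm is at most the capacity [6, §§2.1, 4.2]. Hence, for a.e. $x$ and every $R$, we have $\tau_n\to\infty$ a.s.

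By Girsanov's theorem and localization, the law of a finite-energy solution on $[0,t]$ is absolutely continuous with respect to that of Brownian motion from the same point. So for a.e. $x$, its path on $[0,t]$ a.s. lies in $F_{R,n}$ once $R$, and then $n$, is large enough.

*Uniqueness.* Take such an $x$ that also lies outside the exceptional sets of Part 1 for all the drifts $b1_{F_{R,n}}$. Let $X,Y$ be finite-energy solutions from $x$ with the same $W$. Let $\tau$ be the minimum of $t$ and the first time at which either leaves $F=F_{R,n}$.

Up to time $\tau$, both processes solve the equation with drift $b1_F$. Continue the triple $(X,Y,W)$ after $\tau$ using the kernel $Q_{X_\tau,Y_\tau}$ for that drift. This produces two global solutions for $b1_F$ with the same Brownian motion. By Part 1 they coincide, so $X=Y$ on $[0,\tau]$. Since $R,n,t$ are arbitrary, $X=Y$.

The Yamada–Watanabe coupling of a finite-energy solution with itself consists of two finite-energy solutions. They coincide, so the solution is strong.

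### Part 3

Let $b_n$ be mollifications of $b$. Let $X^n$ solve the corresponding equations, with $X_0^n$ uniform on $[0,1]^d$. Since ${\rm div}\,b_n=0$, the law of $X_t^n$ modulo $\mathbb Z^d$ is uniform for all $t$. Hence
$$\mathbb E\int_0^t|b_n(X^n_s)|^2ds\le t\|b\|_{L^2([0,1]^d)}^2,$$
and the laws of $(X^n,W)$ are tight. Any limit $(X,W)$ also has uniform marginals modulo $\mathbb Z^d$.

For continuous periodic $\beta$,
$$\mathbb E\int_0^t|b_n-\beta|(X^n_s)\,ds=t\|b_n-\beta\|_{L^1([0,1]^d)},$$
and the same identity holds for $b$ and $X$. Letting $\beta\to b$ in $L^1$ shows that the limit solves (1.1). It has finite energy, because its marginals are uniform.

Conditioning on $X_0$ and using periodicity gives a finite-energy solution from a.e. point. By Part 2, it is strong from a.e. point. ∎
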